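\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[A finitely presented group with AF $C^*$-algebra]{An infinite finitely presented simple group whose $C^*$-algebra is AF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an infinite, finitely presented, simple group $G$ such that $C^*(G)$ is AF. Thus Effros's conjecture, that only locally finite groups have AF $C^*$-algebras, fails even among finitely presented groups.

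The group $G$ is the commutator subgroup of the topological full group of a minimal action of $\Z^2\rtimes\Z/2$ on the Cantor set. We study $C^*(G)$ through the tensor powers of the Koopman representation.
\end{abstract}
\maketitle

\section{Introduction}

Which discrete groups have an AF $C^*$-algebra? Countable locally finite groups do, and Effros conjectured that there are no others (see the introduction of \cite{Mo}). For amenable groups, the conjecture has a stronger form, in which AF is replaced by real rank zero.

The stronger form was proved by Kaniuth for nilpotent groups \cite{Ka}, by Scarparo for finitely generated elementary amenable groups \cite{Sc}, and by Moutzouris for elementary amenable groups of finite Hirsch length \cite{Mo}.

Scarparo also tested the conjecture on the topological full group of a Cantor minimal system, which is amenable by \cite{JM}. He showed that the Koopman representation takes the augmentation ideal onto a hereditary subalgebra of the crossed product, whose $K_1$-group then rules out the AF property. Using \cite{BEK}, he pointed out that this obstruction disappears when a flip is added to an odometer. We add a flip in dimension two, and obtain the following.

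\begin{theorem}\label{main}
There is an infinite, finitely presented, simple, amenable group $G$ such that $C^*(G)$ is AF. In particular, $C^*(G)$ has real rank zero.
\end{theorem}

The simple groups coming from minimal $\Z$-actions are never finitely presented \cite{Ma}, and those coming from $\Z^2$-actions need not be amenable \cite{EM}. The first infinite, finitely presented, simple, amenable group was found only recently, by OpenAI \cite{OA}, using polygon exchanges. We work with a different system, introduced in Section \ref{system} and chosen so that the $K$-theoretic obstructions vanish.

In Sections \ref{pres} and \ref{amen}, we show that $G$ is finitely presented and amenable. The strategies come from \cite{OA}: a central extension controlled by $H_2$, and random partitions driven by a correlated field. No result of that paper is used.

In Section \ref{kth}, we deduce from work of Li \cite{Li} that $K_1(C^*(G))=0$ and that $K_0(C^*(G))$ is torsion-free. In Section \ref{koop}, we carry Scarparo's analysis over to all tensor powers of the Koopman representation, and get a decreasing chain of ideals with AF quotients. In Section \ref{corners}, we find large finite-dimensional corners inside these ideals, in the spirit of Lin's tracially AF algebras \cite{LinTAF}. The pieces are put together in Section \ref{af}.

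\section{A self-similar subshift}\label{system}

Let $[n]:=\{1,\dots,n\}$. We denote by $\Z_3$ the $3$-adic integers and by $v$ the $3$-adic valuation. The group $\Gamma:=\Z^2\rtimes\{\pm1\}$ acts on $\Q_3^2$ by $z\mapsto u\pm z$.

For each of the pairs $(\alpha,\beta)=(x,y),(y,x),(x+y,y),(x-y,y)$, we call the three linear forms
\[
\alpha,\qquad \alpha+3\beta,\qquad -2\alpha-3\beta
\]
a \emph{cluster}. Forms in different clusters are independent modulo $3$. If $\ell\neq\ell'$ are in the same cluster, then $\ell$ and $(\ell'-\ell)/3$ form a basis of $\operatorname{Hom}(\Z^2,\Z)$.

A \emph{line} is a set $L=\{\ell=a\}\subset\Q_3^2$, where $\ell$ is one of the twelve forms and $a\in\Z$. A \emph{crossing} is a point lying on at least two lines. There are finitely many $\Gamma$-orbits of crossings. A point $z\in\Z_3^2$ is \emph{generic} if it lies on no line. It then defines a colouring of the lines:
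\begin{equation}\label{colour}
\{\ell=a\}\mapsto v(\ell(z)-a)\bmod 2 .
\end{equation}
Let $X$ be the closure of the set of these colourings, and let $\xi_L\colon X\to\{0,1\}$ be the colour of $L$. Colours are always read modulo $2$.

If generic points converge to $z$, any limit of their colourings satisfies \eqref{colour} on the lines missing $z$. This determines $z$: if $v(\ell(z)-\ell(z'))=k<\infty$, consider $a$ with $v(\ell(z)-a)=k+1$. Hence there is a $\Gamma$-factor map $X\to\Z_3^2$. A \emph{cylinder} is the preimage of a coset of some $3^k\Z_3^2$. We will use the following facts.

\begin{enumerate}
\item[(X1)] The fibre $X_z$ consists of the colourings given by \eqref{colour} on the lines missing $z$ and by $v(\ell(h))$ on the lines through $z$, where $h\in\Q_3^2$ is any vector killed by none of the forms. (Approach $z$ by generic points close to $z+9^kh$.) Taking $h$ near $\ker\ell$, we see that, for each $L\ni z$, there are two points of $X_z$ which differ only at $L$. The stabilizer of $z$ has order at most $2$ and fixes $X_z$ pointwise.
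\item[(X2)] For $x\in X$ and $w\in\Z^2$, there are three clusters whose nine lines through $w$ have a common colour $F_w(x)$. In the remaining cluster $\delta_w(x)$, at least two of the lines through $w$ have the other colour. Indeed, a primitive vector of $\Z_3^2$ is killed modulo $3$ by exactly one cluster, and modulo $9$ by at most one form. Any eleven of the twelve colours determine $F_w$ and $\delta_w$.
\item[(X3)] Generic points have full Haar measure, trivial stabilizers and one-point fibres. So $X$ is a Cantor set, on which $\Z^2$ acts freely and minimally with a unique invariant probability measure $\mu$. Clopen sets are approximated in measure, from inside and outside, by finite unions of cylinders.
\end{enumerate}

A \emph{piecewise map} is a homeomorphism between compact open subsets of $X\times\mathbb N$ which is locally of the form $(x,i)\mapsto(\gamma x,j)$, with $\gamma\in\Gamma$. Let $[[U]]$ be the group of piecewise maps $U\to U$, and $[[\infty]]:=\bigcup_m[[X\times[m]]]$. The group in Theorem \ref{main} is
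\[
G:=[[X]]'.
\]
The \emph{support} of a piecewise map is the clopen set where its germ is non-trivial. A \emph{$3$-cycle} is an element $g$ of order $3$ with support $V\sqcup gV\sqcup g^2V$, for some clopen $V$.

\begin{enumerate}
\item[(X4)] Multiplication by $3^k$ conjugates $\Gamma\curvearrowright X$ to the action of $\Gamma_k:=3^k\Z^2\rtimes\{\pm1\}$ on the cylinder $X^{(k)}$ over $3^k\Z_3^2$. Hence $[[X]]\simeq[[X\times[9^k]]]$, and $[[\infty]]$ has an automorphism $\sigma$ which divides the measures of supports by $9$.
\item[(X5)] By (X3), if $\mu(U)<\mu(V)$, then some piecewise map takes $U$ into $V$. Consequently, a piecewise map between subsets of $U$ of measure less than $\mu(U)/4$ extends to a product of two $3$-cycles in $[[U]]$: use two further copies of its domain.
\item[(X6)] Let $\Sigma\subset X$ be finite, and $[[\Sigma]]$ the group of germs along $\Sigma$ of the piecewise maps preserving $\Sigma$. This is a finite product of groups $S_n$ and $(\Z/2)\wr S_n$, one for each orbit meeting $\Sigma$. It acts by piecewise maps on arbitrarily small clopen neighbourhoods of $\Sigma$.
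\end{enumerate}

\begin{lemma}\label{simple}
For $U\neq\emptyset$, the group $[[U]]'$ is infinite, simple and generated by $3$-cycles.
\end{lemma}
\begin{proof}
The $3$-cycles generate an infinite normal subgroup $N$ of $[[U]]$, which is contained in $[[U]]'$ and is simple by \cite[Theorem 4.1]{Ne}. By (X5), the measure of the support of any element can be reduced by a fifth without changing its coset modulo $N$. Thus, using (X5) again, any two cosets have disjointly supported representatives, and $[[U]]/N$ is abelian.
\end{proof}

Let $M:=C(X,\Z)$. A subgroup $\Lambda\le\Gamma$ and a function $f\in M^\Lambda$ give a map $H_*(\Lambda)\to H_*(\Gamma,M)$.

\begin{lemma}\label{hom}
The group $H_0(\Gamma,M)$ is torsion-free of finite rank. There are finitely many subgroups $C_j\le\Gamma$ of order $2$ and $f_j\in M^{C_j}$ such that $1$ and the $f_j$ induce isomorphisms
\[
H_i(\Gamma)\oplus\bigoplus\nolimits_jH_i(C_j)\to H_i(\Gamma,M),\qquad i\geq1 .
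\]
\end{lemma}
\begin{proof}
Let $M_0:=C(\Z_3^2,\Z)$ and $M_1:=M_0+\sum_LM_0\xi_L$. We examine the three layers of $M_0\subset M_1\subset M$.

First, $H_i(\Gamma,M_0)$ is the limit of the $H_i(\Gamma_k)$ under transfer. Since $\R^2/\Gamma$ is a sphere with four cone points, $H_2(\Gamma)=\Z$, and $H_i(\Gamma)$ is a finite $2$-group for the other $i\geq1$. The transfers have odd index and preserve fundamental classes. So $H_i(\Gamma)\to H_i(\Gamma,M_0)$ is an isomorphism for $i\ge1$, and $H_0(\Gamma,M_0)=\Z[1/3]$.

Second, $\sum f_L\xi_L$, with $f_L\in M_0$, belongs to $M_0$ if and only if each $f_L$ vanishes on $L\cap\Z_3^2$. This is seen at the points which lie on a single line. Hence $M_1/M_0=\bigoplus_LC(L\cap\Z_3^2,\Z)$. This is a sum of twelve modules, induced from the action of a stabilizer $\Gamma_L\simeq\Z/2*\Z/2$ on $\Z_3$. By the same transfer argument, each contributes $\Z[1/3]$ in degree $0$ and $H_i(\Gamma_L)=H_i(\Z/2)^2$ in degree $i\geq1$. The latter classes are induced by the invariant function $\xi_L$.

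Third, a function is in $M_1$ if and only if its restriction to each $X_z$ is an integral combination of $1$ and the $\xi_L$, $L\ni z$. This can only fail at crossings of the finitely many lines on which the function depends. Thus $M/M_1=\bigoplus_zC(X_z,\Z)/\langle1,\xi_L\rangle$, summed over the crossings in $\Z_3^2$. By (X1), each summand is free abelian and is fixed pointwise by its stabilizer. So $M/M_1$ is a finite sum of modules $\Z[\Gamma/C]$ with $|C|\le2$. Their generators lift to $C$-invariant functions, supported near the corresponding fibres.

All the classes of positive degree therefore lift. The connecting maps vanish, and the result follows.
\end{proof}

Let $\K$ be the spectrum of the symmetric monoidal category of compact open sets and piecewise maps. Since the system is minimal and satisfies (X5), the results of Li \cite[Theorems A and B, Corollary 5.20]{Li} apply. They say that $H_*(\K)\simeq H_*(\Gamma,M)$ naturally, and that, for every $U\ne\emptyset$, the canonical maps
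\begin{equation}\label{li}
B[[U]]\to\Omega_0^\infty\K,\qquad B[[U]]'\to\widetilde{\Omega^\infty_0\K}
\end{equation}
are homology equivalences, the tilde denoting the universal cover. The same then holds for intermediate subgroups and covers.

In particular, $[[U]]/[[U]]'=\pi_1\K$, and $[[U]]\cap[[V]]'=[[U]]'$ for $U\subset V$. By Lemma \ref{hom} and the Atiyah--Hirzebruch spectral sequence, $\pi_1\K$ is a finite $2$-group and $\pi_2\K$ is finitely generated.

\section{Finite presentation}\label{pres}

Let $m:=81$, so that $G\simeq[[X\times[m]]]'$. We call the copies of $X$ \emph{tracks}. Let $S$ be the Schur cover of $\Alt(m)$, so $H_1(S)=H_2(S)=0$. In this section, $I$ and $J$ denote five-element subsets of $[m]$. The preimages $S_I\le S$ of the groups $\Alt(I)$ are perfect and generate $S$.

Form the free product of $\Gamma^m\rtimes S$ with one copy $\alpha_L(S)$ of $S$ for each line $L$ through $0$. Let $\rho$ be the inclusion of $S$ in $\Gamma^m\rtimes S$. Write $\gamma^{(i)}$ for $\gamma\in\Gamma$ placed in the $i$-th coordinate, and identify $\Gamma$ with the diagonal. The free product acts on $X\times[m]$, with $\alpha_L(S)$ permuting the tracks over $\{\xi_L=1\}$. Let $P$ be its quotient by the following relations, which hold in this action.

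\begin{enumerate}
\item[(R1)] $\alpha_L(S)$ commutes with $\Gamma_L$. We can then define $\alpha_{\gamma L}:=\gamma\alpha_L\gamma^{-1}$ for all lines.
\item[(R2)] If $P_I$ is generated by $\Gamma^I$, $\rho(S_I)$ and the $\alpha_L(S_I)$ with $0\in L$, then $[P_I,P_J]=1$ whenever $I\cap J=\emptyset$.
\item[(R3)] For each crossing $u$, the groups $\rho(S)$ and $\alpha_L(S)$, $L\ni u$, satisfy all the relations which hold in the action.
\end{enumerate}

The groups in (R3) generate a finite power of $\Alt(m)$ in the action, and one crossing from each orbit suffices. Hence $P$ is finitely presented. By (R2), $\Gamma$ normalizes each $P_I$.

A \emph{resolution} is a finite family of homomorphisms $S\to P$ which take each $S_I$ into $P_I$, have commuting images, and have pointwise product $\rho$. An \emph{event} is a subproduct of a resolution. Finitely many events are \emph{compatible} if they are subproducts of a single resolution. In this case they generate a Boolean algebra. Its operations do not depend on the resolution, because
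\[
\alpha^{\mathrm c}(s)=\alpha(s)^{-1}\rho(s),\qquad(\alpha\wedge\beta)([s,t])=[\alpha(s),\beta(t)].
\]
By (R3), the $\alpha_L$ of the lines through a crossing are compatible events, and satisfy the same Boolean relations as the sets $\{\xi_L=1\}$.

\begin{lemma}\label{compat}
\begin{enumerate}
\item[(i)] If $\beta\le\alpha$ and $\beta'\le\alpha^{\mathrm c}$, then $\beta$ and $\beta'$ have commuting images and are compatible.
\item[(ii)] Pairwise compatible events are compatible.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Given $I$ and $J$, take $s\in S$ with $sI\cap J=\emptyset$. Conjugation by $\alpha(s)$ takes $\beta(S_I)$ to $\beta(S_{sI})$ and fixes $\beta'(S_J)$. By (R2), the images commute. So $\beta$, $\beta'$ and $s\mapsto(\beta(s)\beta'(s))^{-1}\rho(s)$ form a resolution.

(ii) By induction, we can assume that $\beta_1,\dots,\beta_k$ are compatible and that $\alpha$ is compatible with each of them. Let $F$ be the free product of $k+1$ copies of $S$. Let $\Psi\colon F\to S^{\{0,1\}^k}$ embed the $0$-th copy diagonally, and the $i$-th copy diagonally on the coordinates whose $i$-th entry is $1$. As $S$ is perfect, $\Psi$ is onto. Define $h,h_1,h_2\colon F\to P$ by the families
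\[
(\rho,\beta_i),\qquad(\alpha,\alpha\wedge\beta_i),\qquad(\alpha^{\mathrm c},\alpha^{\mathrm c}\wedge\beta_i).
\]
By (i), $h_1$ and $h_2$ have commuting images, and $h=h_1h_2$. Since $h$ kills $\ker\Psi$, the group $h_j(\ker\Psi)$ is central in $h_j(F)$. Now $F$ is perfect and $H_2(S^{\{0,1\}^k})=0$, so $\ker\Psi=[F,\ker\Psi]$. Thus $h_1$ and $h_2$ factor through $\Psi$. Their components take $S_I$ into $P_I$, since $S_I$ is perfect, and they form the required resolution.
\end{proof}

The next lemma shows that the relations at the crossings force the $3$-adic structure. Rules along lines were used for a similar purpose by Greenfeld and Tao \cite{GT}.

\begin{lemma}\label{boole}
The events $\alpha_L$ are compatible, and $\{\xi_L=1\}\mapsto\alpha_L$ extends to a $\Gamma$-equivariant Boolean homomorphism $U\mapsto\alpha_U$ on the clopen subsets of $X$.
\end{lemma}
\begin{proof}
Non-parallel lines are compatible by (R3). By (X2), the events describing $F_w$ and $\delta_w$ can be expressed without using any one given direction. By Lemma \ref{compat}, they are therefore compatible with every $\alpha_L$, and then with each other. Let $\mathcal C$ be the Boolean algebra which they generate, and fix an ultrafilter $y$ on $\mathcal C$.

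Say that a statement about the colours of pairwise non-parallel lines \emph{holds} if its event dominates a member of $y$. By Lemma \ref{compat}, ordinary logic applies within each such family of lines.

We construct cosets $\Lambda_n$ of $3^n\Z^2$, with $\Z^2=\Lambda_0\supset\Lambda_1\supset\cdots$, such that every line meeting $\Lambda_n$ but not $\Lambda_{n+1}$ has colour $n$. Suppose that $\Lambda_n$ has been found. We use bars for images in the affine plane $\Lambda_n/3^{n+1}\Z^2\simeq\mathbb F_3^2$. Its four directions correspond to the clusters.

\emph{Claim.} Let $L,L'$ be non-parallel lines of the same cluster which meet $\Lambda_n$, with $\bar L\neq\bar L'$. Then one of them has colour $n$.

For $n=0$, this is true in $X$, so it follows from (R3). For $n\ge1$, place the origin in $\Lambda_n$, and write $L=\{\ell=3^na\}$ and $L'=\{\ell'=3^na'\}$, with $a\not\equiv a'$ modulo $3$. At their crossing $u$, the form $(\ell'-\ell)/3$ equals $3^{n-1}(a'-a)$. Thus $u\in\Lambda_{n-1}\setminus\Lambda_n$. The nine lines through $u$ of the other clusters miss $\Lambda_n$, so they have colour $n-1$. The claim follows from (X2) and (R3).

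For $w\in\Lambda_n$, there is a cluster $\kappa(w)$ in which at least two of the lines through $w$ have colour different from $n$. Indeed, take $\delta_w$ if $F_w=n$, and any other cluster otherwise. Let $L$ be a line of $\kappa(w)$ meeting $\Lambda_n$, with $\bar w\notin\bar L$. Apply the claim to $L$ and each of the two lines of $\kappa(w)$ through $w$ which are not parallel to $L$. It follows that
\begin{equation}\label{forced}
L\text{ has colour }n.
\end{equation}
In particular, if $\kappa(w)=\kappa(w')$, then $\bar w$ and $\bar w'$ lie on one affine line of that direction. So $\mathbb F_3^2$ is covered by at most four affine lines, with distinct directions. Since $9=3+2+2+2$, there are four of them and they are concurrent. Let $\Lambda_{n+1}$ be their common point. By \eqref{forced}, it has the required property.

The $\Lambda_n$ determine a point $z\in\Z_3^2$, depending on $y$, such that \eqref{colour} holds for every line missing $z$. Of two distinct parallel lines $L,L'$, one misses $z$. By compactness of the space of ultrafilters, there is $c\in\mathcal C$ such that $\alpha_L\wedge c$ and $\alpha_{L'}\wedge c^{\mathrm c}$ are in $\mathcal C$. The events $\alpha_L\wedge c^{\mathrm c}$ and $\alpha_{L'}\wedge c$ are compatible by Lemma \ref{compat}(i). By Lemma \ref{compat}(ii), these four events are compatible, hence so are $\alpha_L$ and $\alpha_{L'}$.

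Therefore, the $\alpha_L$ generate a Boolean algebra. An ultrafilter on it gives a colouring which satisfies \eqref{colour} on the lines missing some $z$. If $z$ is a crossing, then, by (R3), the colours of the lines through $z$ are those defined by some generic $z'$, that is, $v(\ell(z'-z))$. In every case, (X1) shows that the colouring is in $X$. Stone duality gives the homomorphism.
\end{proof}

\begin{theorem}\label{fp}
The group $G$ is finitely presented.
\end{theorem}
\begin{proof}
Let $P_0$ be generated by the $P_I$ with $I\subset[m-2]$. Let $H$ and $G_1$ be the images of $P_0$ and $P$ in $[[X\times[m]]]$, and $Z:=\ker(P_0\to H)$.

The group $H$ contains every $3$-cycle whose three pieces are in three different tracks of $[m-2]$. Any $3$-cycle of $X\times[m-2]$, once subdivided, is conjugated to such cycles by products of such cycles. Thus $H\supset[[X\times[m-2]]]'$. In the same way, $G_1\supset[[X\times[m]]]'$, and $[[X\times[m-4]]]$ is finitely generated.

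We claim that $Z$ is central in $P$. For $i\le m-2$, let $t_i\in S$ be the lift of order $3$ of $(i,m-1,m)$. By (R2) and equivariance,
\[
c(i,\gamma,U):=\gamma^{(i)}\alpha_U(t_i)(\gamma^{(i)})^{-1}
=(\gamma^{(m-1)}\gamma^{(m)})^{-1}\alpha_{\gamma U}(t_i)\,\gamma^{(m-1)}\gamma^{(m)}.
\]
By the first expression, conjugation by $\eta^{(j)}$, $j\le m-2$, replaces $\gamma$ by $\eta\gamma$ if $j=i$, and does nothing otherwise. By the second, conjugation by $\alpha_V(s)$, with $s\in S_I$ and $I\subset[m-2]$, replaces $i$ by $s(i)$ if $\gamma U\subset V$, and does nothing if $\gamma U\cap V=\emptyset$.

Hence, if $g\in P_0$ acts near $(x,i)$ by $(x',i)\mapsto(\gamma x',j)$, then it conjugates $c(i,1,U)$ to $c(j,\gamma,U)$ for all $U$ inside some neighbourhood of $x$. By compactness, $Z$ commutes with every $\alpha_U(t_i)$. It also commutes with every $\gamma^{(m)}$. These elements generate $P$, which proves the claim.

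By \eqref{li}, $H_2(H)$ is finitely generated. The exact sequence $H_2(H)\to Z\to H_1(P_0)$ shows that so is $Z$. Thus the inclusion $H\to G_1$ lifts to the finitely presented group $P/Z$.

Consider the flag complex whose vertices are the piecewise embeddings of $X\times\{m-1,m\}$ in $X\times[m]$, with edges between embeddings with disjoint ranges. By (X5), any four vertices have a common neighbour, so the complex is simply connected. Also by (X5), $G_1$ is transitive on vertices, on ordered edges and on ordered triangles. Edge stabilizers are commensurable with $[[X\times[m-4]]]$, and one vertex stabilizer contains $H$ as a normal subgroup of finite index. By Brown's theorem \cite{Br}, $G_1$ is obtained from this stabilizer, and hence from $H$, by adjoining finitely many generators and relations.

Lift these generators to $P/Z$ and impose these relations. We get a finitely presented group which retracts onto $G_1$. So $G_1$ is finitely presented, and so is its finite index subgroup $[[X\times[m]]]'$.
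\end{proof}

\section{Amenability}\label{amen}

Let $H\le[[X]]$ be the group of piecewise translations, and write $gx=x+c_g(x)$, with $c_g\colon X\to\Z^2$. Let $\pi$ be the Koopman representation. The group $H$ acts affinely on $L^2(X,\mu;\R^2)$ by
\[
g\cdot\phi:=\pi(g)\phi+b_g,\qquad b_g:=-c_g\circ g^{-1}.
\]

In this section, $N$ runs over the powers of $3$. View $x\in X_z$ as a colouring of $\Z^2$, by listing at each point the colours of the lines through it. The points congruent to $z$ modulo $N$ are the corners of a tiling by $N\times N$ squares. A line missing all corners has its colour determined by its position, and boundedly many other lines meet a tile. So the number of possible colourings of a tile is bounded independently of $N$.

Let $t(x):=(z\bmod N)/N\in\R^2/\Z^2$, so that $t(gx)=t(x)+c_g(x)/N$. Define partitions $\mathcal P_0,\mathcal P_1,\mathcal P_2$ of $X$ by recording $t(x)$ together with, respectively, the colouring of the tile containing the origin, of the two tiles along the nearest edge, and of the four tiles around the nearest corner. Ties are broken so that each partition refines the previous one. For each value of $t$, there are boundedly many atoms. Put
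\[
\Delta_0:=\{t_1=0\text{ or }t_2=0\},\quad \Delta_1:=\{t_1=\pm t_2\},\quad \Delta_2:=\{t_1=\tfrac12\text{ or }t_2=\tfrac12\}.
\]
Fix $g\in H$, a locally constant function $\phi$ and a neighbourhood of $\Delta_i$. For $t$ outside this neighbourhood and $N$ large, the tiles recorded by $\mathcal P_i$ contain a large ball about the origin, and remain the same tiles after a bounded translation. Hence $\phi$ and $c_g$ are constant on such an atom of $\mathcal P_i$, and $g$ maps it onto an atom of $\mathcal P_i$.

\begin{lemma}\label{part}
For each locally constant $\phi\colon X\to\R^2$ and all large $N$, there is a probability measure $\nu_{N,\phi}$ on the finite clopen partitions of $X$, with the following properties.
\begin{enumerate}
\item[(i)] Given $g\in H$, for large $N$, $c_g$ is almost surely constant on each cell, and $g_*\nu_{N,\phi}=\nu_{N,g\cdot\phi}$.
\item[(ii)] $\limsup_N\|\nu_{N,\phi}-\nu_{N,\phi'}\|_1\le C\|\phi-\phi'\|_2$, for an absolute constant $C$.
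\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Delta_0\cap \Delta_1\cap \Delta_2=\emptyset$, there are Lipschitz functions $\psi_i\colon\R^2/\Z^2\to[0,\pi/2]$ such that $\psi_i$ vanishes near $\Delta_i$ and $\max_i\psi_i=\pi/2$ everywhere. Select each atom $U$ of each $\mathcal P_i$ independently, with probability
\[
\sin^2\psi_i\big(t(x)+\phi(x)/N\big),\qquad x\in U.
\]
This is well defined for large $N$. The selected atoms cover $X$, and any two are nested or disjoint. Let $\nu_{N,\phi}$ be the law of the partition into maximal selected atoms. Property (i) follows from the remark before the lemma.

Let $d_U$ be the difference of the angles assigned to $U$ by $\phi$ and $\phi'$. The square roots of the two product measures have inner product $\prod\cos d_U$. Hence the $\ell^1$-distance of these measures is at most $2(\sum d_U^2)^{1/2}$. Moreover, $|d_U|$ is at most a constant times $\max_U|\phi-\phi'|/N$, and $\phi-\phi'$ is constant on all but $o(N^2)$ fibres of $t$. This gives (ii).
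\end{proof}

\begin{theorem}\label{amenable}
The group $[[X]]$ is amenable.
\end{theorem}
\begin{proof}
Replacing each germ $x\mapsto\eta x+u$, $\eta=\pm1$, by the germs $(\epsilon x,\epsilon)\mapsto(\epsilon x+\eta\epsilon u,\eta\epsilon)$, $\epsilon=\pm1$, embeds $[[X]]$ in the piecewise translations of $X\times\{\pm1\}$. By (X4), these embed in $H$. So it suffices to treat $H$. Fix a finite set $F\subset H$ and $\epsilon>0$.

Take a Lipschitz function $\chi$ on $\R^2/\Z^2$ with integral $1$, vanishing near $\Delta_0$. Let $T_N:=\sum_{U\in\mathcal P_0}\chi(t(U))E_U$, where $E_U$ is the projection onto $1_U\otimes\R^2$. Testing on cylinders, we see that $T_N\to1$ weakly. The operator $\pi(g)T_N\pi(g)^*-T_N$ has rank $O(N^2)$ and norm $O(1/N)$. It is therefore bounded, and weakly null, in the Hilbert--Schmidt class. We now use convexity, as in Voiculescu's work on quasicentral approximate units \cite{Vo}. Fix $K$ with $\|b_g\|_2<\epsilon K$ for $g\in F$. By Mazur's lemma, some convex combination $T$ of the $T_N$ satisfies
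\[
K\|\pi(g)T\pi(g)^*-T\|_{\mathrm{HS}}+\|Tb_g-b_g\|_2<\epsilon,\qquad g\in F.
\]

Let $W$ be Gaussian white noise on $L^2(X,\mu;\R^2)$. Then $\phi:=KTW$ is a random element of a finite-dimensional space of locally constant functions. For $g\in F$, the law of $g\cdot\phi$ is that of $K\pi(g)T\pi(g)^*W+b_g$. This vector has expected distance less than $\epsilon$ from $KT(W+b_g/K)$, whose law is within $\epsilon$ in norm of the law of $\phi$.

Put $\nu_N:=\mathbb E\,\nu_{N,\phi}$, where $\nu_{N,\phi}$ is some fixed measure if $N$ is too small for $\phi$. By Lemma \ref{part} and dominated convergence, for large $N$ and $g\in F$, we have $\|g_*\nu_N-\nu_N\|_1<(C+2)\epsilon$, and $c_g$ is constant on the cells with probability greater than $1-\epsilon$.

For a partition $\mathcal P$, let $\Omega(\mathcal P)$ be the set of $h\in H$ such that $c_h$ is constant on its cells. This set contains $1$ and injects in $(\Z^2)^{\mathcal P}$. So, for $\delta>0$, it carries a probability measure $m_{\mathcal P}$ proportional to $\exp(-\delta\|c_h\|_\infty)$. If $g\in\Omega(\mathcal P)$, then $\Omega(g\mathcal P)=\Omega(\mathcal P)g^{-1}$ and
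\[
\|m_{g\mathcal P}-m_{\mathcal P}g^{-1}\|_1\le\exp(2\delta\|c_g\|_\infty)-1 .
\]
For small $\delta$, the measure $\int m_{\mathcal P}\,d\nu_N(\mathcal P)$ is thus invariant up to $O(\epsilon)$ under right translation by $F$. This is Reiter's condition.
\end{proof}

\section{$K$-theory}\label{kth}

From now on, $A:=C^*(G)$ and $B:=C(X)\rtimes\Gamma$. These algebras are nuclear and satisfy the UCT \cite{Tu}, and the Baum--Connes conjecture with coefficients holds for $G$ and $\Gamma$ \cite{HK}. By (X3), $B$ is simple and has a unique trace. We represent it on $L^2(X,\mu)$, so that $\pi([[X]])\subset B$.

\begin{lemma}\label{B}
The algebra $B$ is AF, and $\pi_*\colon K_0(C^*([[X]]))\to K_0(B)$ is onto.
\end{lemma}
\begin{proof}
Give $\R^2=\underline E\Gamma$ a cell structure with four orbits of vertices, each with a stabilizer $C$ of order $2$, three free orbits of edges and one free orbit of faces. The algebras $C(X)\rtimes C$ are AF. Hence the Baum--Connes isomorphism gives a complex
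\[
M\to M^3\to\bigoplus\nolimits_CK_0(C(X)\rtimes C),
\]
with homology $E_2,E_1,E_0$, such that $K_1(B)=E_1$ and $0\to E_0\to K_0(B)\to E_2\to0$ is exact.

Since $X^C$ is finite, $K_0(C(X)\rtimes C)$ contains the coinvariants $M_C$, with quotient $\Z^{X^C}$. So our complex contains $C_*(\R^2)\otimes_\Gamma M$, and the quotient is free and concentrated in degree $0$. It follows that $E_0$ contains $H_0(\Gamma,M)$ with free quotient, that $E_1$ is the cokernel of $\bigoplus H_1(C,M)\to H_1(\Gamma,M)$, and that $E_2=M^\Gamma=\Z$. As $\Gamma$ is generated by involutions, Lemma \ref{hom} shows that $K_1(B)=0$ and that $K_0(B)$ is torsion-free.

The same computation with a point in place of $X$ gives $K_*(C^*(\Gamma))=(\Z^6,0)$, and shows that $K_0(C^*(\Gamma))$ maps onto $E_2$. The group $E_0$ is generated by classes $[1_U]$, with $U$ small, and $[1_U(1-\pi(\gamma))/2]$, with $\gamma$ an involution preserving $U$. Each of these is the class of $(1-\pi(g))/2$ for some involution $g\in[[X]]$. Thus $\pi_*$ is onto.

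The algebra $C(X)\rtimes\Z^2$ is simple, monotracial and $\mathcal Z$-stable \cite{Sz,Wi}, so $B$ is $\mathcal Z$-stable \cite{Sa}. The trace has dense range on $K_0(B)$. By the Effros--Handelman--Shen theorem, $B$ has the $K$-theory and trace of a simple AF-algebra. By classification \cite[Theorem A]{CGSTW}, it is AF.
\end{proof}

Let $\Bbbk$ be $\Q$ or $\Z/p$, with $p$ prime. Call $g\in G$ \emph{regular} if its order is finite and invertible in $\Bbbk$, and denote its centralizer in $G$ by $Z(g)$. For $\Bbbk=\Q$, the next lemma is a form of the Baum--Connes Chern character \cite{BC}.

\begin{lemma}\label{deloc}
The group $K_*(A;\Bbbk)$ is spanned by the images of the compositions
\[
K_*(BZ(g);\Bbbk)\to K_*(C^*(Z(g));\Bbbk)\to K_*(A;\Bbbk),
\]
where $g$ is regular, the first map is assembly, and the second is induced by $a\mapsto ae$, for a spectral projection $e$ of $g$.
\end{lemma}
\begin{proof}
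Extend scalars to an algebraic closure $\bar\Bbbk$, and identify the complex roots of unity of order invertible in $\Bbbk$ with those in $\bar\Bbbk$. For a proper $G$-complex $Y$, consider the map
\[
\bigoplus_{(g)\text{ regular}}K_*(EZ(g)\times_{Z(g)}Y^g;\bar\Bbbk)\to K^G_*(Y;\bar\Bbbk)
\]
defined as follows. Push a class to $K_*^{Z(g)}(Y^g;\bar\Bbbk)$, split it as $\sum x_\zeta$ according to the eigenvalues $\zeta$ of $g$ on Kasparov cycles, and induce $\sum\zeta x_\zeta$ to $G$. This is a transformation of $G$-homology theories. It suffices to show that it is an isomorphism, and then take $Y=\underline EG$.

We only need to check orbits $G/H$, with $H$ finite. There the map is
\[
\bigoplus_{(h)\text{ regular in }H}K_*(BZ_H(h);\bar\Bbbk)\to R(H)\otimes\bar\Bbbk .
\]
The ring $R(H)\otimes\bar\Bbbk$ is a product of local rings, indexed by the regular classes. Put $Z:=Z_H(h)$. The elements with regular part conjugate to $h$ form the same conjugacy classes in $H$ and in $Z$. So restriction identifies the factors at $h$ for $H$ and for $Z$, with induction as inverse. The automorphism $V\mapsto\sum\zeta V_\zeta$ of $R(Z)\otimes\bar\Bbbk$ takes the factor at $h$ to the factor at $1$. By Atiyah's completion theorem \cite{At}, the latter is $K^0(BZ;\bar\Bbbk)$, and $K^1(BZ;\bar\Bbbk)=0$. Hence the transpose of our map is an isomorphism.
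\end{proof}

Let $\mathcal W$ be the class of finite products of finite groups and groups $\Gamma\wr S_n$. We saw that $C^*(\Gamma)$ is $KK$-equivalent to $\CC^6$. The $n$-th tensor powers of these algebras are then $KK^{S_n}$-equivalent, by \cite[Theorem 2.1]{Iz} and \cite[Section 2]{CEKN}. Therefore,
\begin{equation}\label{W}
K_1(C^*(\Lambda))=0\text{ and }K_0(C^*(\Lambda))\text{ is free, for }\Lambda\in\mathcal W.
\end{equation}

Call a group $H$ \emph{good} if $K_*(BH;\Bbbk)$ is spanned by the images of the $K_*(B\Lambda;\Bbbk)$, under homomorphisms $\Lambda\to H$ with $\Lambda\in\mathcal W$. Goodness passes to finite products and increasing unions, and to the target of a homomorphism which is onto on $K_*(B-;\Bbbk)$.

\begin{lemma}\label{good}
The group $\pi_1\K$ has exponent $2$. For non-empty compact open sets $U_1,\dots,U_n$, every group between $\prod[[U_k]]'$ and $\prod[[U_k]]$ is good.
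\end{lemma}
\begin{proof}
Consider the following finitely many actions of groups $\Lambda_i$ on clopen sets: $\Gamma$ on $X$, each $C_j$ of Lemma \ref{hom} on the level sets of $f_j$, and the trivial group on sets whose classes form a basis of $H_0(\Gamma,M)\otimes\Bbbk$. They give a map $\Sigma^\infty Y_+\to\K$, where $Y:=\bigsqcup B\Lambda_i$. By Lemma \ref{hom}, there is a composition
\[
\K':=\bigvee S^0\vee\Sigma^\infty B\Gamma\vee\bigvee\nolimits_j\Sigma^\infty BC_j\to\Sigma^\infty Y_+\to\K
\]
which is bijective on $H_i$ for $i\geq1$, and injective on $H_0$. The cokernel on $H_0$ is torsion if $\Bbbk=\Q$, and uniquely $p$-divisible if $\Bbbk=\Z/p$. The same then holds for the homotopy groups of the cofibre. So $\Omega^\infty_0\K'\to\Omega_0^\infty\K$ is a $\Bbbk$-homology equivalence.

By the Barratt--Priddy--Quillen--Segal theorem \cite{Se}, $\Omega_0^\infty\Sigma^\infty Y_+$ has the homology of $\bigcup_r\prod_i\Lambda_i\wr S_r$. Its map to $\Omega_0^\infty\K$ is induced by the actions of these groups on disjoint unions. Hence $[[\infty]]$ is good, and its $\Bbbk$-homology is finite-dimensional in each degree.

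Each step $V$ of the skeletal filtration of $K_*(B[[\infty]];\Bbbk)$ is therefore finite-dimensional. So it is contained in the span of the images of finitely many homomorphisms $\Lambda\to[[\infty]]$, with $\Lambda\in\mathcal W$. Since $\sigma V=V$, we may compose these with any power of the automorphism $\sigma$ of (X4). As the groups $\Lambda$ are finitely generated, we can then conjugate them into any given $[[U]]$. By \eqref{li}, $[[U]]$ is good.

Taking $\Bbbk=\Z/2$, we see that $\pi_1\K$ is generated by images of the groups $\Lambda_i\wr S_r$, hence by classes of involutions. Applying powers of $\sigma$, we can take these involutions with small and disjoint supports. Thus $\pi_1\K$ has exponent $2$, and $[[U]]\to\pi_1\K$ splits for every $U\neq\emptyset$.

Let $H$ be a group as in the statement. Choose non-empty clopen sets $V_k\subsetneq U_k$, a splitting $s\colon(\pi_1\K)^n\to\prod[[U_k\setminus V_k]]$, and an idempotent endomorphism $\epsilon$ of $(\pi_1\K)^n$ whose kernel is the image of $H$. Then $h\mapsto h\,s(\epsilon[h])$ is a homomorphism from the good group $\prod[[V_k]]$ to $H$. It extends the inclusion of $H\cap\prod[[V_k]]$, which is a homology equivalence by \eqref{li}. So $H$ is good.
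\end{proof}

\begin{theorem}\label{K}
$K_1(A)=0$, and $K_0(A)$ is torsion-free.
\end{theorem}
\begin{proof}
We first show that $Z(g)$ is good for regular $g$. Let $Y_k$ be the clopen set on which $k$ is the least positive integer such that $g^k$ has trivial germ. Then $g$ generates an action of $\Z/k$ on $Y_k$. These actions are free outside a finite set $\Sigma$ of fixed points of flips, and $\Sigma=\emptyset$ if $g$ has odd order.

Let $\Phi$ be the centralizer of $g$ in $[[\Sigma]]$. For a small neighbourhood $O$ of $\Sigma$ as in (X6), let $U_k$ be a clopen fundamental domain in $Y_k\setminus O$, and $N_k:=C(U_k,\Z/k)$. As $O$ shrinks, the centralizer of $g$ in $[[X]]$ is the increasing union of the groups
\[
\Phi\times\prod\nolimits_k\big(N_k\rtimes[[U_k]]\big).
\]
Each $N_k$ is $\Bbbk$-acyclic. Let $Z_O$ be the intersection of this product with $G$.

If $\Bbbk=\Z/2$, then $\Phi=1$ and $N_k\subset G$. So $Z_O=(\prod N_k)\rtimes H$, with $H$ as in Lemma \ref{good}. Otherwise, $Z_O$ contains the good group $(\Phi\cap G)\times\prod((N_k\cap G)\rtimes[[U_k]]')$ with index a power of $2$, and the inclusion is onto on $K_*(B-;\Bbbk)$ by transfer. In both cases $Z_O$ is good, hence so is $Z(g)$.

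By Lemma \ref{deloc}, \eqref{W} and naturality of assembly, $K_1(A;\Bbbk)=0$ for all $\Bbbk$, and $K_0(A)\to K_0(A;\Z/p)$ is onto for all $p$. The Bockstein sequences show that $K_0(A)$ and $K_1(A)$ are torsion-free. Since $K_1(A)\otimes\Q=0$, the result follows.
\end{proof}

\section{Tensor powers of the Koopman representation}\label{koop}

Let $\pi_n\colon A\to(B^{\otimes n})^{S_n}$ be given by $g\mapsto\pi(g)^{\otimes n}$. Composing with the trace of $B^{\otimes n}$, we get a trace $\tau_n$ on $A$, with $\tau_n(g)=(1-\mu(\supp g))^n$. The $\tau_n$ converge pointwise to the canonical faithful trace $\tau=\tau_\infty$.

An \emph{$n$-product} is an element $(1-g_1)\cdots(1-g_n)$, where the $g_i$ are $3$-cycles with disjoint supports. Let $I_n$ be the closed ideal of $A$ generated by the $(n+1)$-products. Then $A/I_0=\CC$. Since $1-gh=(1-g)+g(1-h)$, cycles with arbitrarily small supports are enough to generate $I_n$. By Lemma \ref{simple},
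\begin{equation}\label{local}
hy\equiv y\pmod{I_n}
\end{equation}
whenever $y$ is an $n$-product and $h\in G$ is supported away from its cycles.

For $g_0,\dots,g_n$ with disjoint supports and $\epsilon_i\in\{0,1\}$, we have
\[
\pi_j\Big(\prod g_i^{\epsilon_i}\Big)=\Big(1+\sum\epsilon_i(\pi(g_i)-1)\Big)^{\otimes j}.
\]
This has degree at most $j$ in the $\epsilon_i$. Hence $\pi_j(I_n)=0$ for $j\le n$.

We start with a converse for the finite groups of (X6). Given a finite set $\Sigma\subset X$, choose a point $x_o$ in each orbit meeting $\Sigma$. Let $\Omega$ be the set of pairs $(\gamma,x_o)$ whose \emph{endpoint} $\gamma x_o$ is in $\Sigma$. Then $[[\Sigma]]$ acts on $\Omega$, and $\ell^2(\Omega)$ is a subspace of the representation $\bigoplus_o\ell^2(\Gamma)$ of $B$.

\begin{lemma}\label{finite}
Suppose that each orbit meeting $\Sigma$ does so in at least $m$ points, with $m$ large in terms of $n$. If $y\in\CC[[\Sigma]]'$ vanishes on $\ell^2(\Omega)^{\otimes j}$ for all $j\le n$, then $y$ is in the ideal generated by the $(n+1)$-products.
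\end{lemma}
\begin{proof}
Let $\lambda$ be an irreducible representation of $[[\Sigma]]'$ which kills the $(n+1)$-products. We have to find it in some $\ell^2(\Omega)^{\otimes j}$ with $j\le n$.

Take the largest $i\ge0$ such that $\lambda$ does not kill some $i$-product. The range of this product is fixed by the $3$-cycles supported away from its $3i$ points. These cycles generate the subgroup of $[[\Sigma]]'$ with trivial germs at those points. By Frobenius reciprocity, $\lambda$ embeds in the functions on an orbit of $j$-tuples in $\Omega$ with distinct endpoints, for some $j\le3n$. Such an orbit consists of all tuples with distinct endpoints and prescribed points $x_o$. Take $j$ minimal. Then each function $f$ in the image sums to zero over each coordinate.

Suppose that $j>n$. Take such an $f\neq0$ and a tuple $\omega$ with $|f(\omega)|=\|f\|_\infty$. Choose at random $n+1$ disjoint $3$-cycles, each moving one of the first $n+1$ entries of $\omega$ and fixing the other entries. Apply the corresponding $(n+1)$-product to $f$, and evaluate at $\omega$. One term is $f(\omega)$. Each of the others has expectation $O(\|f\|_\infty/m)$, because of the vanishing sums. For large $m$, this contradicts the choice of $\lambda$.
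\end{proof}

\begin{theorem}\label{layers}
For $n\geq1$, the algebra $I_{n-1}/I_n$ has a full corner isomorphic to $B^{\otimes n}\rtimes S_n$, and $\pi_n$ is injective on $I_{n-1}/I_n$. Moreover, $K_0(I_{n-1})\to K_0(I_{n-1}/I_n)$ is onto.
\end{theorem}
\begin{proof}
Let $W:=X^{(k)}$, with $k$ large, and identify $W\times[n]\times[4]$ with a subset of $X$ by translations. The group $[[W]]\wr S_n$ acts on it, leaving the last coordinate alone. This action lies in $G$, because $\pi_1\K$ has exponent $2$.

Fix a primitive cube root of unity $\zeta$. For a clopen box $U=\prod U_i\subset W^n$, let $e_U$ be the product, over $i$, of the $\zeta$-spectral projections of the standard $3$-cycles on $U_i\times\{i\}\times[3]$. It is a multiple of an $n$-product. The projection $e:=e_{W^n}\in I_{n-1}$ commutes with $[[W]]\wr S_n$. Modulo $I_n$, the map $U\mapsto e_U$ is additive in each $U_i$, since the defect is a multiple of an $(n+1)$-product. So we have a covariant pair, and a unital $*$-homomorphism
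\[
\Phi\colon B_n:=C(W^n)\rtimes(\Gamma_k\wr S_n)\to e(A/I_n)e .
\]
By (X4), $B_n\simeq B^{\otimes n}\rtimes S_n$. The action defining $B_n$ is minimal, uniquely ergodic and essentially free, so $B_n$ is simple and has a unique trace. By \eqref{local}, $\Phi$ takes the canonical image of $h\in[[W]]\wr S_n$ to $he$.

Let $p_i\in B$ be the $\zeta$-spectral projection of the image under $\pi$ of the cycle on $W\times\{i\}\times[3]$. The $p_i$ are orthogonal and equivalent to $1_W$, and
\[
\pi_n(e)=\sum_{s\in S_n}p_{s(1)}\otimes\dots\otimes p_{s(n)} .
\]
Thus $\pi_n(e)B^{\otimes n}\pi_n(e)\simeq(1_WB1_W)^{\otimes n}\otimes B(\ell^2(S_n))$. Under this identification, $\pi_n\Phi$ is the regular representation of the crossed product by $S_n$, which is an isomorphism onto the $S_n$-fixed points. This also holds for the algebraic crossed products.

We now show that $\Phi$ is onto. Given $g\in G$, there is $c$ in the algebraic crossed product such that $\pi_n\Phi(c)=\pi_n(ege)$. So it suffices to prove that, if $x\in\CC G$ and $\pi_n(xe)=0$, then $xe\in I_n$.

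Fix $w\in W^n$, and let $\Sigma_0$ consist of the $3n$ points $(w_i,i,l)$, $l\le3$. Take $\Sigma$ as in Lemma \ref{finite}, containing $\Sigma_0$ and its images under the group elements occurring in $x$. Replace each of these elements by one in $[[\Sigma]]'$ with the same germs on $\Sigma_0$. This turns $x$ into some $y\in\CC[[\Sigma]]'$. Let $e_w\in\CC[[\Sigma]]'$ be defined like $e$, using the cycles on $\Sigma_0$.

The element $e_w$ vanishes on $\ell^2(\Omega)^{\otimes j}$ for $j<n$. For $j=n$, its range is supported on tuples with endpoints in $\Sigma_0$, and $y$ acts on this range as $\pi_n(xe)=0$. So Lemma \ref{finite} applies to $ye_w$. By (X6) and \eqref{local}, $xe_U\in I_n$ for every box $U$ inside some neighbourhood of $w$. By compactness and additivity, $xe\in I_n$.

By (X5), an $n$-product with small support is a linear combination of conjugates of projections $e_U$. Hence $e$ is full in $I_{n-1}/I_n$. This algebra is therefore simple, and $\pi_n$ is injective on it.

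For the last assertion, we use the homomorphism $C^*([[W]]\wr S_n)\to I_{n-1}$, $h\mapsto he$. It reduces the problem to showing that $C^*([[X]])^{\otimes n}\rtimes S_n\to B^{\otimes n}\rtimes S_n$ is onto on $K_0$. Induction makes $R:=\bigoplus_nK_0(B^{\otimes n}\rtimes S_n)$ a graded ring, and the images form a subring $R'$. Since $B$ is AF, $R$ is generated by the classes $[P^{\otimes n}\otimes\lambda]$, where $P$ is a finitely generated projective $B$-module and $\lambda$ is a representation of $S_n$. Indeed, for finite-dimensional algebras this is Clifford theory. By Lemma \ref{B}, $P\oplus Q\simeq Q'$ for some $Q,Q'$ which come from $C^*([[X]])$. Then
\[
[P^{\otimes n}\otimes\lambda]=[Q'^{\otimes n}\otimes\lambda]-\sum_{i<n}\operatorname{Ind}_{S_i\times S_{n-i}}^{S_n}[P^{\otimes i}\otimes Q^{\otimes(n-i)}\otimes\lambda],
\]
which lies in $R'$ by induction on $n$.
\end{proof}

The algebra $B^{\otimes n}\rtimes S_n$ is AF because $B$ is, and extensions of AF-algebras are AF \cite[Section III.6]{Da}. By induction, we obtain the following.

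\begin{corollary}\label{quot}
For each $N$, we have $I_N=\bigcap_{n\le N}\ker\pi_n$, the algebra $A/I_N$ is AF, and $K_0(A)\to K_0(A/I_N)$ is onto.
\end{corollary}

\section{Large finite-dimensional corners}\label{corners}

A transversal $T$ of $\Gamma/\Gamma_n$ partitions $X$ into \emph{levels} $tX^{(n)}$, $t\in T$, and so gives an embedding $\Alt(T)\to G$. There are arbitrarily left-invariant transversals. Indeed, in the centred square of side $3^n$, take the translations by the points of the closed upper half, together with $-1$ times the translations by the points of the open upper half. Repeating this inside $\Gamma_n$, we get a F\o lner sequence of transversals $T_k$ such that $\Alt(T_k)\subset\Alt(T_{k+1})$. Let $D_k:=\CC\Alt(T_k)$ and $D:=\bigcup D_k\subset A$.

The \emph{depth} $d(\lambda)$ of an irreducible representation $\lambda$ of $D_k$ is the least $d$ such that $\lambda$ occurs in $\ell^2(T_k)^{\otimes d}$. It is the number of boxes outside the longest row or column of its Young diagram. We denote the normalized trace of $\lambda$ by $\tr_\lambda$. By Corollary \ref{quot}, the unit $z_{k,N}$ of $I_N\cap D_k$ is the sum of the minimal central projections of depth greater than $N$.

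\begin{lemma}\label{char}
As $k\to\infty$:
\begin{enumerate}
\item[(i)] $\max_{\lambda\in\widehat{D_k}}|\tr_\lambda(a)-\tau_{d(\lambda)}(a)|\to0$, for each $a\in D$;
\item[(ii)] $\tau_m(z_{k,N})\to1$, uniformly for $N<m\le\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $a\neq1$ be a group element. It fixes a proportion $\alpha<1$ of $T_k$ which does not depend on $k$, and $\tau_d(a)=\alpha^d$. For large $k$ it has repeated cycle lengths, so we can use the characters of the symmetric group. For fixed depth $d$, the leading term of the character polynomial gives $\tr_\lambda(a)\to\alpha^d$. For large depth, we use Roichman's bound \cite{Ro}: there are absolute constants $b>0$ and $q<1$ such that
\[
|\tr_\lambda(a)|\le\max\{1-d(\lambda)/|T_k|,\,q\}^{b(1-\alpha)|T_k|}.
\]

(ii) There are boundedly many $\lambda$ of depth at most $N$, and each has dimension at most $|T_k|^N$. This settles $m=\infty$. It also settles each finite $m>N$, since $\ell^2(T_k)^{\otimes m}$ has boundedly many irreducible summands. As $z_{k,N}$ increases with $k$, Dini's theorem gives uniformity.
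\end{proof}

We write $\precsim$ for Cuntz subequivalence. For a matrix $y$ over $A$, let $[y]$ be the Cuntz class of $y^*y$. Then $[y+y']\le[y]+[y']$ and $[ayb]\le[y]$. Traces are extended to matrices without normalization.

\begin{lemma}\label{dom}
Let $r,q\in M_s(D)$ be projections with $\tau_m(r)<\tau_m(q)$ for $N<m\le\infty$. Then $c\precsim q$ for every positive $c\in rM_s(I_N)r$.
\end{lemma}
\begin{proof}
Write $z:=z_{k,N}$, and let $\epsilon>0$. Approximate the entries of $c^{1/2}$ by finite sums of left multiples of $(N+1)$-products $x$ whose supports do not cover $X$. This gives
\[
[(c-\epsilon)_+]\le[rz]+\sum\nolimits_x[x(1-z)],
\]
with a finite sum which does not depend on $k$. By Lemma \ref{char}(i), $\tr_\lambda(q)-\tr_\lambda(r)$ has a positive lower bound for $d(\lambda)>N$ and $k$ large. So it suffices to prove the following, for each $x=\prod_{i=0}^N(1-g_i)$ and each $\delta>0$. For large $k$, the class $[x(1-z)]$ is dominated by a sum of $4^{N+1}$ classes of elements of $zD_k$, each with normalized rank less than $2\delta$ in every $\lambda$.

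Take a cylinder $Z$ disjoint from the supports of the $g_i$. Choose a large set $T'$ of levels of some $T_{k_0}$, lying in $Z$ but not covering it. Let $f\in\CC\Alt(T')$ be the sum of the minimal central projections of depth at most $N$. Then $1-f\in I_N$, so $1-z\le f$. We can assume that $\tau(f)<\delta$, so $\tau_m(f)<\delta$ for all $m$ beyond some $m_0$.

In the rest of $Z$, choose disjoint sets $Z_0,\dots,Z_N$, each consisting of five levels. Let $b_i\in D$ cyclically permute three levels of $Z_i$. We take the levels so small that the support projection of $1-b_i$ has $\tau_m$-value less than $\delta$ for $m\le m_0$.

By (X3) and the F\o lner property, $g_i=l_ig_i'$, where $l_i$ and $g_i'$ are restrictions of $g_i$ to complementary invariant clopen sets, $l_i\in\Alt(T_k)$, and $\mu(\supp g'_i)\to0$ as $k\to\infty$. Expand $x$ using $1-g_i=(1-l_i)+l_i(1-g_i')$. The term $\prod(1-l_i)$ is killed by $1-z$. Hence
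\[
[x(1-z)]\le\sum_{J\neq\emptyset}\Big[\prod_{i\notin J}(1-l_i)\prod_{i\in J}(1-g_i')\,f\Big].
\]

Fix $J$. Number the levels of $Z_i$ so that $b_i=(1\,2\,3)$. If $a_i$ is the cycle $(3\,4\,5)$ over a clopen part $V$ of a level, then $a_ib_ia_i^{-1}b_i^{-1}$ is a $3$-cycle over $V$. For large $k$, (X5) allows us to conjugate the $g_i'$, $i\in J$, to commutators of this form, while fixing $f$ and the $l_i$, $i\notin J$. Expanding once more, we bound the $J$-th term by $2^{|J|}$ times the class of
\[
\prod_{i\notin J}(1-l_i)\prod_{i\in J}(1-b_i)\,f\in zD_k .
\]
The rank of this element is at most that of $f$, and at most that of $1-b_i$ for $i\in J$. By Lemma \ref{char}(i), its normalized rank is less than $2\delta$ in every $\lambda$, for large $k$.
\end{proof}

Let $\mathcal Q=\overline{\bigcup Q_j}$ be the universal UHF-algebra, with $Q_j=M_{j!}$. By \cite[Theorem B]{Sch}, amenability of $G$ gives a unital embedding $\theta\colon A\to\mathcal Q$ with $\tr\circ\theta=\tau$. Let $\theta_j\colon A\to Q_j$ be its composition with the trace-preserving conditional expectation.

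The averaging in the next proof is modelled on Matui and Sato's use of property (SI) \cite{MS}.

\begin{lemma}\label{TA}
Let $F\subset A$ be finite and $\epsilon>0$. There is $N$ such that, for all large $j$, there is an embedding $\iota\colon Q_j\to I_N$ with the following properties, where $r:=1-\iota(1)$.
\begin{enumerate}
\item[(i)] $\|a-rar-\iota\theta_j(a)\|<\epsilon$ for $a\in F$.
\item[(ii)] $c\precsim\iota(p)$ for every positive $c\in rI_Nr$ and every projection $p\in Q_j$ with $\tr(p)\geq\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
We can assume that $1\in F=F^{-1}\subset G$. Fix $\eta>0$, small in terms of $\epsilon$, and a finite set $S\subset G$ with $|gS\triangle S|<\eta|S|$ for $g\in F$.

\emph{Step 1: towers.} Let $x_0\in X$ lie over a generic point. Every non-trivial element of $G$ moves infinitely many points of $\Gamma x_0$. So $G$ acts essentially freely on $\{0,1\}^{\Gamma x_0}$, with the product measure $\nu$ of weights $(2/3,1/3)$. The Ornstein--Weiss lemma \cite{OW} gives finitely many disjoint towers $\bigsqcup_{s\in S_i}sV_i$, $i\geq1$, whose shapes are as invariant as we like and whose union has measure as close to $1$ as we like. We can take the $V_i$ clopen.

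Split $V_i=V_i'\sqcup V_i''$ into clopen sets, with $\eta/2<\nu(V_i'')/\nu(V_i)<\eta$. In each $S_i$, take a maximal disjoint family of translates $St$, and let $V_0$ be the union of the corresponding sets $tV_i''$. Then $\nu(V_0)>\eta/(8|S|^2)$. The sets $sV_0$, $s\in S$, and $sV_i'$, $s\in S_i$, are all disjoint.

Choose $f_i\colon G\to[0,1]$ such that $|f_i(gs)-f_i(s)|\le\eta$ for $g\in F$, that $Fs\subset S_i$ whenever $f_i(s)\ne0$, and that $f_i=1$ on almost all of $S_i$. Put $f:=\sum_{i,s}f_i(s)1_{sV_i}$ and $R:=S^{-1}\{f\neq1\}$. With suitable towers, $\nu(R)<\nu(V_0)$ and $\nu\{f\ne1\}<\eta$.

\emph{Step 2: moving the towers into $D$.} The rest of the proof involves finitely many elements $h\in G$ and finitely many coordinates $\gamma x_0$. Take a cylinder $U\ni x_0$ such that these sets $\gamma U$ are disjoint, and each $h$ acts on each of them as a single element of $\Gamma$. For large $k$, there are three levels $t_1,t_2,t_3\in T_k$ inside $U$ such that all the $\gamma t_l$ are in $T_k$. Identify the coordinate function at $\gamma x_0$ with the $\zeta$-spectral projection of the cycle $(\gamma t_1\ \gamma t_2\ \gamma t_3)$. Our functions become elements of $D$, the measure $\nu$ becomes $\tau$, and the relevant translations by $G$ become conjugations.

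\emph{Step 3: an approximate intertwiner.} Fix $N$ such that, for $m>N$, the trace $\tau_m$ is very close to $\tau$ on $1_{V_0}$ and on the $1_{V_i'}$. Below, $o(1)$ refers to $j\to\infty$. Take projections $p_i$, $i\geq1$, and $p_0$ in $Q_j$, within $o(1)$ of $\theta_j(1_{V_i})$ and $\theta_j(1_R)$.

Given $j$, take $k$ large, and an embedding $\kappa\colon Q_j\to z_{k,N}D_k$ such that $\tr_\lambda\kappa(1)\in(1-3\eta,1-2\eta)$ whenever $d(\lambda)>N$. This is possible because these $\lambda$ have dimension at least $|T_k|-1$. By Lemma \ref{char}, $\tau_m(\kappa(1))>1-4\eta$ for $N<m\le\infty$, and there are $v_i\in D_k$ with
\[
v_i^*v_i=\kappa(p_i)\quad(i\geq0),\qquad v_0v_0^*\le1_{V_0},\qquad v_iv_i^*\le1_{V_i'}\quad(i\geq1).
\]
Put $\psi:=\kappa\theta_j$ and $f':=(1-f^2)^{1/2}$, and define
\[
w:=\sum_{i\ge1}\sum_{s\in S_i}f_i(s)\,s\,v_i\,\psi(s^{-1})+|S|^{-1/2}\sum_{s\in S}s\,v_0\,\psi(s^{-1}f').
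\]
The terms have orthogonal ranges, and $1_{sR}f'=f'$ for $s\in S$. Hence
\[
w^*w=\psi(f^2)+\psi(f'^2)+o(1)=\kappa(1)+o(1).
\]
Let $g\in F$. After reindexing, the first sum contributes at most $\eta+o(1)$ to $\|gw-w\psi(g)\|$. The second contributes $O(\sqrt\eta)+o(1)$, because $|gS\triangle S|<\eta|S|$ and $\|gf'-f'g\|\le\sqrt{2\eta}$. Let $u\in I_N$ be the partial isometry in the polar decomposition of $w$, and $\iota:=u\kappa(\cdot)u^*$. Then (i) holds.

\emph{Step 4: the remainder.} Let $q$ be the sum of the projections $sv_iv_i^*s^{-1}$, over $i\geq1$ and the $s$ with $f_i(s)=1$. Disjointness of the towers gives $qww^*q=q+o(1)$. Thus $\|qr\|=o(1)$, and $r\precsim1-q$. Furthermore, $1-q$ is equivalent to
\[
r':=1_{\{f\neq1\}}\oplus\bigoplus_{f_i(s)=1}(1_{V_i}-v_iv_i^*),
\]
which is a projection over $D$. For $N<m\le\infty$,
\[
\tau_m(r')=1-\tau_m(\kappa(1))\,\nu\{f=1\}+o(1)<6\eta<\tau_m(\kappa(p)).
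\]
Since $\kappa(p)$ is equivalent to $\iota(p)$, Lemma \ref{dom} gives (ii).
\end{proof}

\section{The AF property}\label{af}

In the situation of Lemma \ref{TA}, the quotient $rAr/rI_Nr=A/I_N$ is AF. We will use this several times. For a positive matrix $a$ over $A$, put $a_t:=(a-t)_+$ and $d_m(a):=\lim_n\tau_m(a^{1/n})$.

\begin{lemma}\label{sr}
The algebra $A$ has stable rank one.
\end{lemma}
\begin{proof}
Let $x\in A$ be non-invertible and $\epsilon>0$. Let $p$ be the spectral projection of $|\theta_j(x)|$ for $[0,\epsilon)$. As $\tau$ is faithful, $\tr(p)$ has a positive lower bound $\eta$ for large $j$. Moreover, $\theta_j(x)$ is within $\epsilon$ of $u(1-p)$, for some invertible $u\in Q_j$. Apply Lemma \ref{TA} to $\{x\}$ and $\min\{\epsilon,\eta\}$.

The invertible elements of $A/I_N$ are dense, and they lift, since they form a connected group. So $rxr$ is within $\epsilon$ of $y(r-c)$, with $y$ invertible in $rAr$ and $c\in rI_Nr$. It therefore suffices to approximate $(r-c)\oplus0$ by invertible elements of the corner with unit $r+\iota(p)$.

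Since $c^*c\precsim\iota(p)$, we can approximate $c$ by $st$, with $s\in rA\iota(p)$ and $t\in\iota(p)Ar$. For every $\delta>0$, the matrix
\[
\begin{pmatrix}r-st&\delta s\\-\delta t&\delta^2\iota(p)\end{pmatrix}
\]
has Schur complement $r$, so it is invertible.
\end{proof}

\begin{lemma}\label{comp}
Let $a,b\in M_s(A)$ be positive and $\delta>0$. If $d_\infty(a)<d_\infty(b_\delta)$, and $a\precsim b_\delta$ modulo every $I_N$, then $a\precsim b$.
\end{lemma}
\begin{proof}
Let $0<\epsilon<\delta$. Apply Lemma \ref{TA} to the entries of $a$ and $b$, with a small tolerance and $j$ large. We get
\[
[a_{3\epsilon}]\le[(rar)_{2\epsilon}]+[\iota(\theta_j(a)_{2\epsilon})],\qquad[(rbr)_\epsilon]+[\iota(\theta_j(b)_\epsilon)]\le[b].
\]
Lifting the comparison from $A/I_N$, we find a positive $c\in M_s(rI_Nr)$ such that $[(rar)_{2\epsilon}]\le[(rbr)_\epsilon]+[c]$. The normalized rank of $\theta_j(b)_\epsilon$ exceeds that of $\theta_j(a)_{2\epsilon}$ by at least $(d_\infty(b_\delta)-d_\infty(a))/2$. By Lemma \ref{TA}(ii), $[c]+[\iota(\theta_j(a)_{2\epsilon})]\le[\iota(\theta_j(b)_\epsilon)]$. Therefore $a_{3\epsilon}\precsim b$.
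\end{proof}

\begin{theorem}\label{rr}
The algebra $A$ has real rank zero.
\end{theorem}
\begin{proof}
We begin with two observations on $K_0$.

(a) \emph{If $y\in K_0(A/I_m)$ is positive modulo $I_{m-1}$ and $\tau_m(y)>0$, then $y\geq0$.} Write $y=[P]+y'$, with $P$ a projection and $y'\in K_0(I_{m-1}/I_m)$. By Lemma \ref{char}(ii), $\tau_m$ has norm one on $I_{m-1}$. So there is a projection $P'\le P$ over $I_{m-1}/I_m$ with $\tau_m([P']+y')>0$. This algebra is simple and AF, with a unique trace up to scaling. Hence $[P']+y'\ge0$, and $y\geq0$.

(b) \emph{The functions $m\mapsto\tau_m(y)$, $y\in K_0(I_N)$, are dense in $C(\{N+1,\dots,\infty\},\R)$.} For $n>N$ and $t\in[0,1]$, take a subprojection of $z_{k,n-1}$ with normalized rank close to $t$ in each block. By Lemma \ref{char}(ii), its function approximates $t1_{[n,\infty]}$. The functions $t1_{[n,\infty]}$ generate a dense subgroup.

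A $C^*$-algebra of stable rank one has real rank zero if each Cuntz class is the supremum of an increasing sequence of classes of projections \cite[Corollary 5]{CEI}. So, given a positive matrix $a$ and $\epsilon>0$, it suffices to find a projection $p$ with $a_\epsilon\precsim p\precsim a$. We can assume that $\epsilon=7$, and that the spectrum of $a$ contains $[0,7]$.

Choose $d_\infty(a_5)<c_1<c_2<d_\infty(a_3)$. There is $N$ such that $d_m(a_6)<c_1$ and $c_2<d_m(a_2)$ for $N<m\le\infty$. Over the AF-algebra $A/I_N$, there is a projection whose Cuntz class is between $[a_6]$ and $[a_2]$. By Corollary \ref{quot} and (b), its $K_0$-class lifts to $x=[P]-[P']\in K_0(A)$, with $c_1<\tau_m(x)<c_2$ for $N<m\le\infty$.

For $N'>N$, choose projections $p_\pm$ over $A/I_{N'}$ such that $a_7\precsim p_-\precsim a_6$ and $a_2\precsim p_+\precsim a_1$. Applying (a) repeatedly, we get $[p_-]\le x\le[p_+]$. Thus
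\[
a_7\oplus P'\precsim P\precsim a_1\oplus P'
\]
modulo every $I_{N'}$, and the corresponding inequalities for $d_\infty$ are strict. By Lemma \ref{comp}, $a_7\oplus P'\precsim P\precsim a\oplus P'$ over $A$. In particular, $P$ is equivalent to $p\oplus P'$ for some projection $p$. In stable rank one, projections can be cancelled from Cuntz inequalities \cite[Section 4]{RW}. Hence $a_7\precsim p\precsim a$.
\end{proof}

We will use the stable uniqueness theorem of Dadarlat and Eilers \cite[Theorem 4.5]{DE}, in the following form. Let $E$ be a unital $C^*$-algebra, and $\vartheta\colon A\to E$ a unital $*$-homomorphism which takes non-zero elements to full elements. Let $\phi,\psi\colon A\to M_2(E)$ be $*$-homomorphisms with the same $KK$-class and $\phi(1)=\psi(1)$. Given a finite set and a tolerance, there is $n$ such that $\phi\oplus\vartheta^{\oplus n}$ and $\psi\oplus\vartheta^{\oplus n}$ are unitarily equivalent on that set, up to that tolerance.

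\begin{theorem}\label{AF}
The algebra $A$ is AF.
\end{theorem}
\begin{proof}
Take increasing finite sets $F_k\subset A$ with dense union. Apply Lemma \ref{TA} to $F_k$ and $1/k$, obtaining $N_k$, $j_k\geq k$, $\iota_k$ and $r_k$.

The image of $F_k$ in $A/I_{N_k}$ is within $1/k$ of a finite-dimensional subalgebra. By real rank zero, this subalgebra lifts to a finite-dimensional $E_k\subset r_kAr_k$, and $r_kI_{N_k}r_k$ has an approximate unit of projections commuting with $E_k$. Take $e_k$ far enough in this approximate unit. For $a\in F_k$, we then have, up to $O(1/k)$,
\begin{equation}\label{split}
a\approx(r_k-e_k)b+e_kae_k+\iota_k\theta_{j_k}(a),\qquad\text{for some }b\in E_k .
\end{equation}
The three terms lie in orthogonal corners, and the first lies in a finite-dimensional algebra.

We pass to $A_\infty:=\prod A/\bigoplus A$. The projection $e:=(e_k)$ commutes with $A$, so $\phi(a):=ae$ defines a $*$-homomorphism. The $\iota_k$ induce an embedding $\iota\colon\mathcal Q\to A_\infty$. Finite-dimensional subalgebras of $A_\infty$ lift. By \eqref{split} and Bratteli's local characterization of AF-algebras \cite[Section III.3]{Da}, it suffices to prove the following. The map $\phi\oplus\iota\theta$ takes each finite set arbitrarily close to a finite-dimensional subalgebra of the corner with unit $e+\iota(1)$.

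Choose $i_k,n_k\to\infty$ with $i_k!\,n_k\le k$. The commutant of $Q_{i_k}$ in $Q_{j_k}$ contains a unital copy of $M_{n_k}$. Its matrix units give an infinite sequence of orthogonal projections $q_1,q_2,\dots\le\iota(1)$, which are equivalent in the commutant of $\iota(\mathcal Q)$. By Lemma \ref{TA}(ii),
\begin{equation}\label{tiny}
e\precsim\iota(p)q_1\quad\text{for every non-zero projection }p\in\mathcal Q.
\end{equation}
Let $E:=q_1A_\infty q_1$ and $\vartheta:=q_1\iota\theta\colon A\to E$. This map factors through a unital copy of $\mathcal Q$, so it takes non-zero elements to full elements. By \eqref{tiny}, we can regard $E':=(e+q_1)A_\infty(e+q_1)$ as a corner of $M_2(E)$.

Since $A$ has real rank zero and $K_1(A)=0$, all its ideals and corners have trivial $K_1$. By \cite{LinExp}, every unitary matrix over a corner of $A$ is therefore a limit of unitaries with finite spectrum. So it is joined to $1$ by a path of length at most $4$. Consequently, $K_1(E)=0$.

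By Theorem \ref{K}, $K_0(A)$ is torsion-free, and $\tau$ has dense range on it. With the strict order given by $\tau$, it is thus the dimension group of a simple, unital, monotracial AF-algebra $C$. By \cite[Corollary C]{CGSTW}, which realizes morphisms of Elliott invariants that are faithful on traces, there is a unital embedding $\jmath\colon A\to C$ inducing the identity on $K_0$.

The map $(\phi\oplus\vartheta)_*\colon K_0(C)=K_0(A)\to K_0(E')$ preserves the unit. It is also positive. Indeed, if $\tau(x)>0$, then $\vartheta_*(x)$ dominates every multiple of $[e]$, by \eqref{tiny}, whereas $\phi_*(x)\geq-s[e]$ for some $s$. Since $E'$ has stable rank one, this map is induced by a unital $*$-homomorphism $\chi\colon C\to E'$.

By the UCT and the vanishing of $K_1(A)$ and $K_1(E)$, the maps $\phi\oplus\vartheta$ and $\chi\jmath$ have the same $KK$-class. For every $n$, we can write
\[
\iota\theta=\vartheta\oplus\vartheta^{\oplus n}\oplus\vartheta',\qquad\vartheta':=(\iota(1)-q_1-\dots-q_{n+1})\,\iota\theta .
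\]
By stable uniqueness, $\phi\oplus\iota\theta$ is unitarily equivalent to $\chi\jmath\oplus\vartheta^{\oplus n}\oplus\vartheta'$, on any given finite set and up to any given tolerance. The latter map factors through the AF-algebra $C\oplus\mathcal Q$. This finishes the proof.
\end{proof}

Theorem \ref{main} follows from Lemma \ref{simple} and Theorems \ref{fp}, \ref{amenable} and \ref{AF}. Note that $G$ contains a copy of $\Gamma$, by the proof of Theorem \ref{layers}. So a finitely presented group with an AF $C^*$-algebra need not even be periodic.

By \cite{Sc}, an infinite group of this kind cannot be elementary amenable. We do not know whether it can have many finite quotients.

\begin{question}
Is there an infinite, finitely presented, residually finite group whose $C^*$-algebra is AF?
\end{question}

\end{document}
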